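\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\ls}{\tfrac{\lambda_s}{\lambda}}
\newcommand{\tq}{\tilde q}
\newcommand{\bl}{\bar\lambda}

\title{Finite-Time Blow-Up in the Energy Space for the $L^2$-Critical Two-Dimensional Zakharov--Kuznetsov Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $H^1$ solutions of $\partial_tu+\partial_{x_1}(\Delta u+u^3)=0$ on $\R^2$ whose mass is slightly larger than that of the ground state. We prove that every such solution with non-positive energy blows up in finite time. No spatial decay is assumed. In this range of masses, every finite-time blow-up solution concentrates one bubble, which escapes to infinity; its scale satisfies $\lambda_t\in L^2$, and the radiation converges in $L^2$. In particular, the rate $(T-t)^{-1/2}$ never occurs. We also find the optimal moment condition for the stable law
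\[
\lambda(t)\sim\ell_0(T-t)^{1/(3-c)} .
\]
This law was known under a right-hand moment of order $21$. It holds under a moment of any order $K>3/2$, and it can fail for $K=3/2$. When $K>3/2$, the radiation converges in $H^s$ in the optimal range $s<c/2$.
\end{abstract}

\section{Introduction}

The cubic Zakharov--Kuznetsov (ZK) equation in the plane is
\begin{equation}\label{ZK}
\partial_tu+\partial_{x_1}(\Delta u+u^3)=0,\qquad u(0)=u_0\in H^1(\R^2).
\end{equation}
It conserves the mass $\int u^2$ and the energy $E(u)=\frac12\int|\nabla u|^2-\frac14\int u^4$; we write $E_0=E(u_0)$. It is invariant under translations, under $u\mapsto-u$, under $u\mapsto u(-t,-x_1,x_2)$, and under the mass-preserving scaling $u\mapsto\lambda u(\lambda^3t,\lambda x)$. Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q-Q^3=0$, and put
\[
Q_{\lambda,z}=\lambda^{-1}Q\big((\cdot-z)/\lambda\big).
\]
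These profiles travel in the $x_1$-direction with speed $\lambda^{-2}$. We use the following local theory.

\begin{theorem}[\cite{LP1}, {\cite[Theorem 4.1]{LP2}}]\label{lwp}
Problem \eqref{ZK} is locally well-posed in $H^1$. The maximal solution $u\in C([0,T);H^1)$ satisfies $u,\partial_{x_1}u\in L^2_{\rm loc}([0,T);L^\infty)$. If $T<\infty$, then $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\uparrow T$.
\end{theorem}

By Weinstein's inequality \cite{W}, solutions with $\|u_0\|_{L^2}<\|Q\|_{L^2}$ are global and bounded in $H^1$. Chen, Lan and Yuan \cite{CLY2} excluded $H^1$ blow-up at the threshold mass. Just above it, in the range
\begin{equation}\label{window}
0<\|u_0\|_{L^2}^2-\|Q\|_{L^2}^2<\alpha^*\ll1,
\end{equation}
the first blow-up result is due to Farah, Holmer, Roudenko and Yang.

\begin{theorem}[\cite{FHRY}]\label{fhry}
If \eqref{window} holds and $E_0<0$, then $u$ blows up in finite or infinite time.
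\end{theorem}

Bozgan, Ghoul, Masmoudi and Yang obtained a finite blow-up time, and the rate, for localized data. The constant $c\approx1.66$ is defined in \eqref{defc} below.

\begin{theorem}[{\cite[Theorem 2.3]{BGMY}}]\label{bgmy}
Let $u_0=Q+\varepsilon_0$, with $\varepsilon_0$ small in $H^1$ and $\int_{x_1>0}x_1^{21}\varepsilon_0^2<1$. If $E_0\le0$ and $u$ is not a soliton, then $T<\infty$. Solutions from this class that blow up in finite time while staying near the solitons form a relatively open set, and satisfy $\|\nabla u(t)\|_{L^2}\sim C(T-t)^{-1/(3-c)}$. Their radiation converges in $L^p$, $2\le p<\infty$, to a limit that is not in $H^{c/2}$.
\end{theorem}

Finite-time blow-up at this rate was obtained independently in \cite{CLY1}, with a moment of order $100$. Both works follow the analysis of the critical generalized KdV (gKdV) equation by Martel and Merle \cite{MM} and by Martel, Merle and Rapha\"el \cite{MMR1}, where decay on the right is also assumed. Recently Bozgan \cite{Bo} used slowly decaying tails to construct solutions near $Q$ with scales
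\begin{equation}\label{exotic}
\lambda(t)\sim\ell(T-t)^{\nu},\quad \nu>\tfrac12,\qquad\text{and}\qquad
\lambda(t)\sim\ell\sqrt{T-t}\,|\log(T-t)|^{-\nu},\quad \nu>\tfrac12 .
\end{equation}
So some decay is needed for the stable rate. We show that none is needed for finite-time blow-up, and we determine the order of the moment that the stable rate requires.

\section{Main Result}

\subsection{Preliminaries and Motivation}

Let $\Lambda=1+y\cdot\nabla$ and $L=-\Delta+1-3Q^2$. Following \cite{BGMY}, set
\begin{equation}\label{defc}
g_Q(y_2)=\int_\R\Lambda Q\,dy_1,\qquad C_Q=\tfrac14\|g_Q\|_{L^2(\R)}^2,\qquad
c=\frac{2\big((1-\partial_{y_2}^2)^{-1}g_Q,g_Q\big)}{\|g_Q\|_{L^2(\R)}^2}.
\end{equation}
We measure the distance to the solitons with the tubes
\[
\cU_\delta=\Big\{u\in H^1:\ \inf_{\lambda>0,\,z\in\R^2}\|\lambda u(\lambda\cdot+z)-Q\|_{H^1}<\delta\Big\}.
\]
On the basis of numerical experiments, Klein, Roudenko and Stoilov \cite{KRS} conjectured that localized data of supercritical mass blow up in finite time, at spatial infinity, with rate $(T-t)^{-1/2}$. Our first theorem shows that under \eqref{window} blow-up does take place at infinity, but never at that rate.

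\subsection{Main Theorems}

There are universal constants $\alpha^*,\delta^*>0$ for which the following two theorems hold.

\begin{theorem}[The energy space]\label{A}
Let $u_0\in H^1(\R^2)$ satisfy \eqref{window}.
\begin{itemize}
\item[(a)] If $E_0\le0$, then $u$ blows up in finite time, both forward and backward.
\item[(b)] Suppose that $T<\infty$, with any value of $E_0$. After replacing $u$ by $-u$ if necessary, there are $C^1$ functions $\lambda>0$ and $X=(X_1,X_2)$ on an interval $[t_0,T)$, and $u^*\in L^2$, such that as $t\uparrow T$
\[
u(t)-Q_{\lambda(t),X(t)}\to u^*\ \text{ in }L^2,\qquad \lambda\|\nabla u\|_{L^2}\to\|\nabla Q\|_{L^2},\qquad X_1\to+\infty,
\]
and $X_2$ converges. Moreover $\|u^*\|_{L^2}^2=\|u_0\|_{L^2}^2-\|Q\|_{L^2}^2$ and $\lambda_t\in L^2(t_0,T)$. In particular,
\begin{equation}\label{rate}
(T-t)^{1/2}\|\nabla u(t)\|_{L^2}\to\infty,\qquad \int_{t_0}^T\frac{dt}{(T-t)^2\|\nabla u(t)\|_{L^2}^2}<\infty .
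\end{equation}
\end{itemize}
\end{theorem}

\begin{theorem}[The optimal moment]\label{B}
Let $K>3/2$. Let $u_0\in H^1(\R^2)$ satisfy \eqref{window} and $\int_{x_1>0}x_1^Ku_0^2<\infty$.
\begin{itemize}
\item[(a)] If $T<\infty$, then for some $\ell_0>0$,
\begin{equation}\label{stable}
\lambda(t)\sim\ell_0(T-t)^{\frac1{3-c}},\qquad X_1(t)\sim\frac{3-c}{c-1}\,\ell_0^{-2}(T-t)^{-\frac{c-1}{3-c}},
\end{equation}
and $u(t)-Q_{\lambda(t),X(t)}\to u^*$ in $H^s$ for every $s<c/2$.
\item[(b)] If $T=\infty$ and $u(t)\in\cU_{\delta^*}$ for all large $t$, then there are parameters such that $\lambda\to\lambda_\infty>0$, $X_1\sim t/\lambda_\infty^2$, $X_2$ converges, and $\lambda u(t,\lambda\cdot+X)\to Q$ in $L^2_{\rm loc}$.
\item[(c)] For each $M>0$, the condition $T<\infty$ is open, for the $H^1$ topology, among the data satisfying \eqref{window} and $\int_{x_1>0}x_1^Ku_0^2\le M$.
\item[(d)] Statement (a) is false for $K=3/2$. There are data with $E_0<0$, arbitrarily close to $Q$ in $H^1\cap L^2(|x_1|^{3/2}dx)$, for which $(T-t)^{1/(3-c)}\|\nabla u(t)\|_{L^2}$ has no limit in $(0,\infty)$.
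\end{itemize}
\end{theorem}

\subsection{Detailed Comments}

\begin{itemize}
\item[(1).] Theorem \ref{A}(a) decides the alternative in Theorem \ref{fhry}, adds the case $E_0=0$, and removes the moment condition from the first assertion of Theorem \ref{bgmy}. It provides an open subset of $H^1$ of data that blow up in finite time.

\item[(2).] Among the laws in \eqref{exotic} with arbitrary real $\nu$, the integral in \eqref{rate} converges exactly when $\nu>\frac12$. Thus both ranges constructed in \cite{Bo} are optimal. The square-root rate was excluded in \cite{Bo} under additional hypotheses on the tail and on the modulation. For gKdV, by contrast, blow-up at a finite point is possible \cite{MP}.

\item[(3).] In Theorem \ref{B} the moment need not be small. By Theorem \ref{bgmy}, the range $s<c/2$ cannot be enlarged.

\item[(4).] Some conclusions of \cite{BGMY} are not extended to $K>3/2$. We do not reprove $u^*\notin H^{c/2}$, and we obtain $L^p$ convergence only for $2\le p<4/(2-c)$, by Sobolev embedding. Theorem \ref{B}(b) uses an $H^1$ tube and $L^2_{\rm loc}$ convergence, whereas their trichotomy uses an $L^2$ tube and $H^1_{\rm loc}$ convergence.

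\item[(5).] Apart from classical results, we rely only on the time-independent facts from \cite{BGMY} listed in Proposition \ref{input}. Two of them are proved there by interval arithmetic: the virial inequality, and the enclosure of $c$. The enclosure is needed only for the $H^s$ convergence.
\end{itemize}

\subsection{Heuristics and Outline of the Proof}

Write $u=\lambda^{-1}(Q+bP+\varepsilon)$ in the variables of the soliton, and let $\cN$ be the square of a local $L^2$ norm of $\varepsilon$. The formal law is $\lambda_s=-b\lambda$, $b_s+cb^2=0$, where $ds=\lambda^{-3}dt$. The papers \cite{BGMY,CLY1} follow the ratio $b/\lambda^c$. We follow $\beta=b/\lambda$, as a function of the distance $\tau=\int\lambda^{-2}dt$ travelled by the soliton. With $n=\cN^{1/2}/\lambda$, it obeys the Riccati inequality
\[
\frac{d\beta}{d\tau}+\frac{c-1}2\beta^2\lesssim n^2 .
\]
Since $c>1$, a bound on $\int n^2d\tau$ gives one on $\int\beta^2d\tau=\int b^2\lambda^{-4}dt$. For negative energy we have $b\gtrsim|E_0|\lambda^2$, up to errors of size $\cN$. The lifespan is then finite.

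The size of $n$ is that of the radiation which the soliton meets on its way. So $\int n^2d\tau$ is essentially the squared $L^2$ norm of the trace of the radiation on a curve, and in two dimensions the $H^1$ norm controls such a trace. To make this rigorous, we subtract the small solution $q$ of \eqref{ZK} issued from the initial radiation. We bound its flux through the soliton by Kato-type identities, and control what remains by a single weighted $L^2$ functional. For zero energy, we apply the resulting estimate a second time, backward from a late time.

The exponent $3/2$ arises as follows. A moment of order $K$ for $u_0$ gives one of order $K-1$ for $\nabla u$ at later times, hence one of order $K-\frac12$ for the trace. The stable law needs the trace to be integrable, which is ensured by $K-\frac12>1$.

Several tools come from earlier work. Subtracting a small solution is the device of \cite{MMR3} for prescribed tails. A weight that is exponential in the physical distance to the soliton is used in \cite{Bo}, following work of Manatova on gKdV. The role of the $L^2$ trace of the tail is also observed in \cite{Bo}, as an obstruction to the square-root law. Kato's identity \cite{Kato} and its analogue for the energy are standard for ZK; see \cite{CMPS}. The test function of Section \ref{s:opt} is that of \cite[Lemma 4.6]{BGMY}, with one term omitted.

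Sections \ref{s:prof}--\ref{s:boot} lead to the main estimate, Proposition \ref{key}. Sections \ref{s:rig}--\ref{s:opt} deduce the theorems from it.

\medskip\noindent\textbf{Notation.} We write $\|\cdot\|_p$ for the $L^p$ norm, $(\cdot,\cdot)$ for the $L^2$ product, and $\|f\|_\Theta^2=\int\Theta f^2$ for a weight $\Theta$. The symbols $\partial_1,\partial_2$ are spatial derivatives, and a prime on a weight means $\partial_1$. The class $\mathcal Y$ consists of the smooth functions each of whose derivatives is $O((1+|y|)^Ne^{-|y|})$ for some $N$. The letter $\mu$ denotes positive constants.

\section{The Approximate Solution and the Virial Form}\label{s:prof}

Recall that $Q\in\mathcal Y$, $L\nabla Q=0$, $L\Lambda Q=-2Q$, and that $\Lambda$ is skew-adjoint. Put $\alpha=1.01$ and $\varphi=1+e^{y_1/\alpha}$.

\begin{proposition}[\cite{BGMY}]\label{input}\
\begin{itemize}
\item[(i)] {\rm(Lemmas 3.9, 4.4.)} There is a smooth $P$, even in $y_2$ and vanishing as $y_1\to+\infty$, such that $\partial_1P\in\mathcal Y$ and
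\[
\partial_1LP=\Lambda Q,\quad (P,\nabla Q)=0,\quad (P,Q)=C_Q>0,\quad \big(\Lambda P+3\partial_1(QP^2),Q\big)=cC_Q .
\]
The limit $F(y_2)=P(-\infty,y_2)$ solves $-F''+F=-g_Q$.
\item[(ii)] {\rm(Proposition 2.1, Theorem E.2.)} We have $1<c<2$, and in fact $1.66<c<1.67$.
\item[(iii)] {\rm(Lemma B.8.)} Let $\mathcal L=-3\partial_1^2-\partial_2^2+1-\frac1{4\alpha^2}-3Q^2+6Q\partial_1Q\,\varphi/\varphi'$. For $z\in H^1$,
\[
(\mathcal Lz,z)\ge\mu\|z\|_{H^1}^2-\mu^{-1}\sum_f\big(z,f/\sqrt{\varphi'}\big)^2,\qquad f\in\{Q,\varphi\Lambda Q,\varphi\partial_1Q,\varphi\partial_2Q\}.
\]
\item[(iv)] {\rm(Theorem 10.1.)} For every $\delta^*>0$ there is $\alpha^*>0$ such that, if $u\ne0$, $\|u\|_2^2\le\|Q\|_2^2+\alpha^*$ and $E(u)\le\alpha^*\|\nabla u\|_2^2$, then $u$ or $-u$ lies in $\cU_{\delta^*}$.
\end{itemize}
\end{proposition}

Our approximate solution is $V=Q+bP$, without a cut-off. From $P=-\int_{y_1}^\infty\partial_1P$ we get
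\[
|P|+|\nabla P|+|\Lambda P|\lesssim\Pi:=e^{-|y_2|/4}\min(1,e^{-y_1/4}).
\]
For small $\epsilon_0>0$ and $0<\theta\le0.004$, define
\[
\phi=1+\frac{e^{y_1/\alpha}}{1+\epsilon_0e^{y_1/\alpha}},\qquad \Phi=\phi\,e^{\theta y_1},\qquad \omega=e^{-0.995|y|},\qquad
\mathcal O=\{Q,\phi\Lambda Q,\phi\partial_1Q,\phi\partial_2Q\}\subset\mathcal Y .
\]
Once $\epsilon_0$ is fixed, $\phi\asymp1$ and $\phi'\asymp e^{-|y_1|/\alpha}$. Since $1/\alpha+0.004<0.995<1-0.004$, we have, uniformly in $\theta$,
\begin{equation}\label{wts}
\omega+\omega\Phi+\theta\Phi\lesssim\Phi'\lesssim\Phi,\qquad \Phi^2/\Phi'\lesssim\omega^{-1},\qquad |f|(1+|y_1|)e^{\theta|y_1|}\lesssim\omega\quad(f\in\mathcal Y).
\end{equation}
Let $\|f\|_{\rm ul}=\sup_S\|f\|_{H^1(S)}$, where $S$ ranges over unit squares. Each of $\omega,\Phi,\Phi'$ is comparable to a constant on every $S$. Summing the Gagliardo--Nirenberg and Sobolev inequalities over squares gives, for $k=3,4$ and $\Theta\in\{\Phi,\Phi'\}$,
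\begin{equation}\label{sob}
\int\omega|f|^k\lesssim\|f\|_{\rm ul}^{k-2}\|f\|_\omega^2,\qquad
\int\Theta|fg|w^2\lesssim\sup_S\|f\|_{L^2(S)}\|g\|_{\rm ul}\int\Theta(|\nabla w|^2+w^2).
\end{equation}
The virial form and the dissipation are
\[
\mathcal B_\Phi(w)=\int\big(3(\partial_1w)^2+(\partial_2w)^2+w^2-3Q^2w^2\big)\Phi'-w^2\Phi'''+6Q\partial_1Q\,w^2\Phi,\qquad D(w)=\int(|\nabla w|^2+w^2)\Phi' .
\]

\begin{lemma}\label{virial}
One can fix $\epsilon_0$ and $\kappa_0\in(0,0.004]$ so that, uniformly for $0<\theta\le\kappa_0$,
\[
\mathcal B_\Phi(w)\ge\mu D(w)-C\sum_{f\in\mathcal O}(w,f)^2 .
\]
\end{lemma}

\begin{proof}
We first treat the weight $\phi$. Let $g=\phi''/\phi'$. A direct computation gives $|g|\le1/\alpha$ and $\frac12g'-\frac14g^2=-\frac1{4\alpha^2}$. With $z_*=z\sqrt{\phi'}$, integration by parts therefore yields
\[
\mathcal B_\phi(z)=(\mathcal Lz_*,z_*)+6\int Q\partial_1Q\Big(\frac\phi{\phi'}-\frac\varphi{\varphi'}\Big)z_*^2 .
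\]
The difference in parentheses is $O(\epsilon_0(1+e^{y_1/\alpha}))$, so the last term is $O(\epsilon_0)\|z_*\|_2^2$. Both $1/\sqrt{\phi'}$ and $\phi/\sqrt{\phi'}$ are $O(e^{|y_1|/(2\alpha)})$, uniformly in $\epsilon_0$. By dominated convergence, the four functions $f/\sqrt{\phi'}$, $f\in\mathcal O$, tend in $L^2$ as $\epsilon_0\to0$ to those of Proposition \ref{input}(iii). For $\epsilon_0$ small we obtain
\[
\mathcal B_\phi(z)\ge\mu\int(|\nabla z|^2+z^2)\phi'-C\sum_{f\in\mathcal O}(z,f)^2 .
\]
Now take $z=e^{\theta y_1/2}w$, so that $D(w)\asymp\int(|\nabla z|^2+z^2)(\phi'+\theta\phi)$. Since $|\phi''|+Q^2\phi\lesssim\phi'$,
\[
\mathcal B_\Phi(w)=\mathcal B_\phi(z)+\theta\int\big(3(\partial_1z)^2+(\partial_2z)^2+z^2\big)\phi+O(\theta)D(w).
\]
Finally, $(z,f)=(w,f)+O(\theta)D(w)^{1/2}$ by \eqref{wts}. The lemma follows for $\theta$ small.
\end{proof}

\section{Modulation Equation}

Let $u(t)\in\cU_\delta$ on an interval, with $\delta$ small. There are unique $C^1$ functions $\lambda>0$, $X\in\R^2$ and $b\in\R$ such that
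\begin{equation}\label{dec}
\lambda u(t,\lambda y+X)=Q+\eta=V+\varepsilon,\qquad (\varepsilon,f)=0\ \ (f\in\mathcal O),\qquad \|\eta\|_{H^1}+|b|\lesssim\delta .
\end{equation}
This follows from the implicit function theorem. Indeed, $Q$ is orthogonal to $\Lambda Q$ and $\nabla Q$. So, up to sign, the Jacobian at $Q$ of the four conditions is $C_Q$ times the Gram determinant of $\Lambda Q,\partial_1Q,\partial_2Q$ in $L^2(\phi\,dy)$. Note that
\begin{equation}\label{scale}
\lambda\|\nabla u\|_2=\|\nabla Q\|_2+O(\|\nabla\eta\|_2),\qquad \lambda^2|E_0|\lesssim\delta .
\end{equation}
From now on $y=(x-X)/\lambda$, and $\tilde g(y)=\lambda g(t,\lambda y+X)$ for any function $g$. The radiation is $v=u-Q_{\lambda,X}$, so that $\tilde v=\eta$. Set
\[
ds=\lambda^{-3}dt,\qquad m_0=\ls+b,\qquad m=(m_1,m_2)=\tfrac{X_s}\lambda-(1,0),\qquad \cN=\|\varepsilon\|_\omega^2 .
\]
Using $V-\Delta V-V^3=bLP-3b^2QP^2-b^3P^3$, we find
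\begin{equation}\label{eps}
\varepsilon_s=\partial_1L\varepsilon+\ls\Lambda\varepsilon+m\cdot\nabla\varepsilon-\partial_1R+m_0\Lambda Q+m\cdot\nabla Q+\cR,
\end{equation}
where
\[
R=3(V^2-Q^2)\varepsilon+3V\varepsilon^2+\varepsilon^3,\qquad
\cR=-b_sP+b\ls\Lambda P+b\,m\cdot\nabla P-\partial_1(3b^2QP^2+b^3P^3).
\]

\begin{lemma}
We have
\begin{gather}
|m_0|+|m|\lesssim b^2+\cN^{1/2},\qquad |\cR|\lesssim(b^2+\cN)\Pi,\label{mod}\\
C_Q(b_s+cb^2)=b\big[(\varepsilon,\Lambda Q+6PQ\partial_1Q)+m_0(\Lambda P,Q)\big]+O(\cN+|b|^3),\label{beq}\\
\lambda^2E_0+C_Qb=\big(\tfrac12+O(\delta^2)\big)\|\nabla\eta\|_2^2+O(b^2+\cN).\label{energy}
\end{gather}
\end{lemma}

\begin{proof}
Let $\mathrm{Mod}=|m_0|+|m|$. By \eqref{sob}, $\int\omega|R|\lesssim|b|\cN^{1/2}+\cN$. Pairing \eqref{eps} with $\phi\Lambda Q$ and $\phi\nabla Q$, and inverting the Gram matrix, gives $\mathrm{Mod}\lesssim\cN^{1/2}+b^2+|b_s|+\delta\,\mathrm{Mod}$. Pairing with $Q$, and using $L\partial_1Q=0$ and Proposition \ref{input}(i), gives
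\[
C_Q(b_s+cb^2)=(b-m_0)(\varepsilon,\Lambda Q)-m\cdot(\varepsilon,\nabla Q)+(R,\partial_1Q)+bm_0(\Lambda P,Q)+O(|b|^3).
\]
Hence $|b_s|\lesssim b^2+\cN+(|b|+\cN^{1/2})\mathrm{Mod}$, and \eqref{mod} follows. Since $(R,\partial_1Q)=6b(\varepsilon,PQ\partial_1Q)+O(\cN+b^4)$, we also get \eqref{beq}. Finally, $E(Q)=0$ and $(\eta,Q)=C_Qb$, so
\[
\lambda^2E_0=-C_Qb+\tfrac12\|\nabla\eta\|_2^2-\int\big(\tfrac32Q^2\eta^2+Q\eta^3+\tfrac14\eta^4\big).
\]
This gives \eqref{energy}, by \eqref{sob} and $\|\eta\|_4^4\lesssim\delta^2\|\nabla\eta\|_2^2$.
\end{proof}

We now introduce
\[
d\tau=\lambda\,ds=\lambda^{-2}dt,\qquad \beta=b/\lambda,\qquad n=\cN^{1/2}/\lambda,
\]
and denote $d/d\tau$ by a dot. Then $\dot X=(1,0)+m$, and \eqref{mod}--\eqref{beq} give
\begin{equation}\label{ode}
|\dot\lambda/\lambda+\beta|\lesssim n+\lambda\beta^2,\qquad |\dot\beta+(c-1)\beta^2|\lesssim|\beta|n+n^2+|b|\beta^2 .
\end{equation}
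In particular, for $\delta$ small,
\begin{equation}\label{ric}
\dot\beta+\tfrac{c-1}2\beta^2\le Cn^2 .
\end{equation}

\section{Energy Estimates}

We work on an interval $I=[t_0,t_1)$ under the following hypotheses, for some $\bl>0$:
\begin{itemize}
\item[\textbf{(H1)}] $u(t)\in\cU_\delta$ and $\lambda(t)\le\bl$ on $I$, and $\bl^2|E_0|\le\delta$;
\item[\textbf{(H2)}] $u(t_0)=Q_{\lambda_0,z_0}+q_0$ for some $\lambda_0,z_0$, with $\|q_0\|_2+\bl\|\nabla q_0\|_2\le\delta$.
\end{itemize}

\begin{remark}\label{start}
Let $\delta^*=\delta/C_0$, with $C_0$ large. If $u(t)\in\cU_{\delta^*}$ on $I$ and $\sup_I\lambda\le\bl\le10\lambda(t_0)$, then (H1)--(H2) hold with $q_0=v(t_0)$, by \eqref{dec} and \eqref{scale}. Once $\delta$ is fixed in Section \ref{s:boot}, this defines $\delta^*$, and Proposition \ref{input}(iv) defines $\alpha^*$.
\end{remark}

Whenever (H1)--(H2) are used, we rescale and translate so that $\bl=1$ and $X_1(t_0)=\tau(t_0)=1$. Then $\frac34\tau\le X_1\le\frac54\tau$. Let $q$ be the solution of \eqref{ZK} with $q(t_0)=q_0$. It is global, and $\|q(t)\|_{H^1}\lesssim\delta$. With a small $\kappa\in(0,\kappa_0]$, fixed in Proposition \ref{lyap}, put
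\[
p=\|\tq\|_\omega,\qquad r=p/\lambda,\qquad \nu^2=\int q^2e^{-\kappa|x_1-X_1|}dx\lesssim\delta^2 .
\]

\subsection{The Flux of the Free Radiation}

We use the weight $\sigma=1$ and the weights $\sigma(\xi)=(2+\xi_+)^k\log^l(2+\xi_+)$ with $k>0$, $l\ge0$. For $l=0$ we write $\sigma_k$. In $\|g\|_\sigma$, the weight is evaluated at $x_1$. Define
\[
\Fl_\sigma[g]=\int_I\frac{\sigma(\tau)}{\lambda^3}\int g^2e^{-|y_1|/2}\,dx\,dt .
\]
We have $\omega\le e^{-|y_1|/2}e^{-|y_2|/3}$, and $\|g\|_\infty^2\le\|g\|_2\|g'\|_2$ on $\R$. This gives the trace inequality
\begin{equation}\label{trace}
\|\tilde g\|_\omega^2\lesssim\lambda\int\|g\|_{L^2_{x_2}}\|\partial_2g\|_{L^2_{x_2}}e^{-|y_1|/2}dx_1 .
\end{equation}
In particular $p^2\lesssim\lambda\delta^2$. For two weights $\sigma,\hat\sigma$, the Cauchy--Schwarz inequality then gives
\begin{equation}\label{trace2}
\int\sqrt{\sigma(\tau)\hat\sigma(\tau)}\;\frac{\|\tilde g\|_\omega^2}{\lambda^2}\,d\tau\lesssim\Fl_\sigma[g]^{1/2}\,\Fl_{\hat\sigma}[\partial_2g]^{1/2}.
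\end{equation}

\begin{lemma}\label{flux}
Assume {\rm(H1)--(H2)} and $\int_I(\lambda_s/\lambda)^2ds\le1$.
\begin{itemize}
\item[(i)] For $i=0,1$,
\[
\sup_I\,\sigma(\tau)\int|\nabla^iq|^2e^{-\kappa|x_1-X_1|}dx+\Fl_\sigma[\nabla^iq]\lesssim\|q_0\|_\sigma^2+\|\nabla^iq_0\|_\sigma^2 .
\]
\item[(ii)] If $\partial_tg+\partial_1\Delta g=f$, then
\[
\Fl_\sigma[g]+\Fl_\sigma[\lambda\nabla g]\lesssim\Big(\|g(t_0)\|_\sigma+\int_I\|f\|_\sigma dt\Big)^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1: Monotonicity.} Let $\Theta(t,x_1)\ge0$ be non-decreasing in $x_1$, and let $e=|\nabla q|^2-\frac12q^4$. Integration by parts gives
\begin{align}
\frac d{dt}\int q^2\Theta&=\int q^2(\Theta_t+\Theta''')-\int\big(3(\partial_1q)^2+(\partial_2q)^2-\tfrac32q^4\big)\Theta',\label{kato}\\
\frac d{dt}\int e\,\Theta&=\int e\,\Theta_t+\int(\partial_1q)^2\Theta'''-\int\big((\Delta q+q^3)^2+2|\nabla\partial_1q|^2-6q^2(\partial_1q)^2\big)\Theta' .\notag
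\end{align}
Set $\rho_0=\int q^2dx_2$ and $\rho_1=\int(e+q^2)dx_2$. We have $\sup_{x_1}\rho_0\le\|q\|_2\|\partial_1q\|_2\lesssim\delta^2$. For fixed $x_1$, with norms in $L^2_{x_2}$,
\begin{equation}\label{slice}
\int q^4dx_2\le\rho_0\|q\|\|\partial_2q\|,\qquad \int q^2(\partial_1q)^2dx_2\le\rho_0\|\partial_1q\|\|\partial_2\partial_1q\| .
\end{equation}
Hence $\rho_1$ lies between $\frac12$ and $1$ times $\int(|\nabla q|^2+q^2)dx_2$, and
\begin{equation}\label{mono}
\frac d{dt}\int\rho_i\Theta\,dx_1\le\int\rho_i\,\mathcal A\Theta\,dx_1,\qquad \mathcal A\Theta:=\Theta_t+2|\Theta'''|+C\delta^2\Theta',\qquad i=0,1 .
\end{equation}

\textbf{Step 2: Choice of weights.} Let $\psi(\xi)=(1+e^{-\xi/10})^{-1}$ and
\[
\Omega(\xi)=\sigma(0)+\int_0^\infty\psi(\xi-\xi')\sigma'(\xi')\,d\xi'\asymp\sigma(\xi).
\]
Both $\psi$ and $\Omega$ satisfy $|h''|\le h'/10$ and $|h'''|\le h'/100$; also $\psi'\le\psi/10$ and $\Omega'\le\Omega/10$. Below, $\Omega$ is evaluated at $x_1-\tau/2$ and $\psi$ at $y_1$.

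Since $\tau_t=\lambda^{-2}\ge1$, we have $\mathcal A\Omega\le0$. Thus $\int\rho_i\Omega$ is non-increasing. For $\Theta=\psi\Omega$,
\[
\Theta_t=-\lambda^{-3}\big(1+m_1+\ls y_1\big)\psi'\Omega-\tfrac12\lambda^{-2}\psi\Omega',\qquad
|\Theta'''|\le0.01\lambda^{-3}\psi'\Omega+0.07\lambda^{-2}\psi\Omega' .
\]
Using $|\ls y_1|\le\frac14+(\ls)^2y_1^2$ and $y_1^2\psi'\lesssim1$, we get
\[
\mathcal A\Theta\le-\tfrac12\lambda^{-3}\psi'\Omega+C\lambda^{-3}(\ls)^2\Omega .
\]
Integrating \eqref{mono}, and using the bound on $\int\rho_i\Omega$ for the last term, we obtain
\[
\int_I\lambda^{-3}\int\rho_i\psi'\Omega\,dx_1\,dt\lesssim\int\rho_i(t_0)\sigma\,dx_1 .
\]
Since $X_1-\tau/2\ge\tau/4$ and $\lambda\le1$, we have $\sigma(\tau)e^{-|y_1|/2}\lesssim\psi'\Omega$ and $\sigma(\tau)e^{-\kappa|x_1-X_1|}\lesssim\Omega$. This proves (i).

For (ii), use \eqref{kato} with the quartic term replaced by the source term $2\int fg\Theta$. The weight $\Omega$ bounds $\sup_I\int g^2\Omega$. The weight $\psi\Omega$ then bounds both fluxes, because $\Theta'\ge\lambda^{-1}\psi'\Omega$.

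These computations are justified by smoothing the data, truncating the integral that defines $\Omega$, and passing to the limit in the integrated inequalities.
\end{proof}

\subsection{The Lyapunov Functional}

Take $\theta=\kappa\lambda$ in the definition of $\Phi$, and set
\[
w=\varepsilon-\tq,\qquad \cF=\int w^2\Phi,\qquad G=\cF/\lambda,\qquad D=D(w).
\]
These quantities make sense. Indeed, $u-q$ equals $Q_{\lambda_0,z_0}$ at time $t_0$. Apply Kato's identity to $u-q$, with bounded increasing approximations of $e^{2\kappa x_1}$. By Theorem \ref{lwp} and Gronwall's lemma, $e^{\kappa x_1}(u-q)$ belongs to $L^\infty_tL^2\cap L^2_tH^1$ on compact time intervals. So $\cF$ is locally absolutely continuous and the computation below is legitimate. By \eqref{wts},
\begin{equation}\label{comp}
\cN\lesssim\min(D,\cF)+p^2,\qquad \kappa\lambda\cF\lesssim D .
\end{equation}

\begin{proposition}\label{lyap}
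One can fix $\kappa$ so that the following holds for $\delta_1$ and $\delta$ small. Under {\rm(H1)--(H2)}, as long as $|\beta|+G\le\delta_1$,
\begin{equation}\label{G}
\dot G+\mu(G+n^2)\le C(r^2+\beta^4+\nu\beta^2).
\end{equation}
\end{proposition}

\begin{proof}
Let $W=V+\tq$. Subtracting the equation of $\tq$ from \eqref{eps} gives
\begin{equation}\label{weq}
\begin{aligned}
w_s={}&\ls\Lambda w+m\cdot\nabla w+\partial_1\big(w-\Delta w-(W+w)^3+W^3\big)\\
&-3\partial_1(V^2\tq+V\tq^2)+m_0\Lambda Q+m\cdot\nabla Q+\cR .
\end{aligned}
\end{equation}
We have $\Phi_s=\ls\theta y_1\Phi$. This term cancels the contribution of the factor $e^{\theta y_1}$ to $2\ls(\Lambda w,w\Phi)=-\ls\int y_1\Phi'w^2$. Hence $\cF_s=-\mathcal B_\Phi(w)+f_1+\dots+f_5$, where
\begin{align*}
f_1&=2(m_0\Lambda Q+m\cdot\nabla Q,w\Phi),\\
f_2&=-m_1\int w^2\Phi'-\ls\int y_1\phi'e^{\theta y_1}w^2,\\
f_3&=2(\cR,w\Phi),\\
f_4&=\int\big[3(W^2-Q^2)w^2+4Ww^3+\tfrac32w^4\big]\Phi'-\int\big[6(W\partial_1W-Q\partial_1Q)w^2+2w^3\partial_1W\big]\Phi,\\
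f_5&=-6\int\partial_1(V^2\tq+V\tq^2)\,w\Phi .
\end{align*}

\textbf{Step 1: The virial form and $f_1$.} For $f\in\mathcal O$ we have $(w,f)=-(\tq,f)=O(p)$. By Lemma \ref{virial}, $\mathcal B_\Phi(w)\ge\mu D-Cp^2$. For $f\in\{\Lambda Q,\partial_1Q,\partial_2Q\}$, \eqref{wts} gives $(w,\Phi f)=(w,\phi f)+O(\kappa D^{1/2})$. By \eqref{mod} and \eqref{comp},
\[
|f_1|\le C(b^2+p+D^{1/2})(p+\kappa D^{1/2}).
\]
These constants do not depend on $\kappa$. We fix $\kappa$ so small that $|f_1|\le\frac\mu2D+C(p^2+b^4)$. From now on, constants may depend on $\kappa$.

\textbf{Step 2: $f_2$ and $f_3$.} Since $|y_1|\phi'\lesssim\phi$ and $\int\Pi^2\Phi\lesssim1/\lambda$,
\[
|f_2|\lesssim\delta D+(|b|+\cN^{1/2})\cF,\qquad |f_3|\lesssim(b^2+\cN)G^{1/2}.
\]

\textbf{Step 3: $f_4$.} We have $\|W-Q\|_{\rm ul}+\|w\|_{\rm ul}\lesssim\delta$, so the first integral is $O(\delta D)$ by \eqref{sob}. In the second, write
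\[
\partial_1W=\partial_1Q+b\partial_1P+\partial_1\tq,\qquad W\partial_1W-Q\partial_1Q=(W-Q)\partial_1Q+W(b\partial_1P+\partial_1\tq).
\]
The terms containing $\partial_1Q$ or $\partial_1P$ are $O(\delta D)$, because $\omega\Phi\lesssim\Phi'$. For those containing $\partial_1\tq$, we use
\begin{equation}\label{gain}
\|\partial_1\tq\|_2\lesssim\delta\lambda,\qquad \lambda\Phi\lesssim\Phi' ,
\end{equation}
together with \eqref{sob}. Thus $|f_4|\lesssim\delta D$.

\textbf{Step 4: $f_5$.} Write $V^2\tq+V\tq^2=Q\tq(Q+2bP+\tq)+(b^2P^2\tq+bP\tq^2)$. In the first part, integrate by parts. In the second, consider first the terms where $\partial_1$ falls on $P$. By \eqref{wts} and \eqref{sob}, all these terms are bounded by
\[
C\int\omega(|\tq|+\tq^2)(|\partial_1w|+|w|)\Phi\lesssim D^{1/2}\Big(\int\omega(\tq^2+\tq^4)\Big)^{1/2}\lesssim pD^{1/2}.
\]
Two terms remain. Since $|P|\sqrt\Phi\lesssim e^{-\theta|y_1|/2}$, \eqref{gain} gives $b^2\int P^2|\partial_1\tq||w|\Phi\lesssim b^2G^{1/2}$. Moreover, $\|e^{-\theta|y_1|/2}\tq\|_4^2\lesssim\nu\delta$ and $\|w\sqrt\Phi\|_4^2\lesssim D/\lambda$ by the Gagliardo--Nirenberg inequality. Therefore
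\[
|b|\int|P\tq\,\partial_1\tq\,w|\Phi\lesssim|b|\cdot\delta\lambda\cdot\nu^{1/2}(D/\lambda)^{1/2}\lesssim\delta(D+\nu b^2).
\]

\textbf{Step 5: Conclusion.} Sum these bounds, and use $\dot G=\lambda^{-2}(\cF_s-\ls\cF)$. By \eqref{comp}, $G+n^2\lesssim D/\lambda^2+r^2$. We obtain
\[
\dot G+\mu(G+n^2)\lesssim r^2+\beta^4+\nu\beta^2+(\beta^2+n^2)G^{1/2}+(|\beta|+n)G .
\]
The terms $n^2G^{1/2}$, $|\beta|G$ and $nG$ are $O(\delta_1^{1/2})(G+n^2)$, and can be absorbed. Young's inequality handles $\beta^2G^{1/2}$.
\end{proof}

\section{Closing the Bootstrap}\label{s:boot}

\begin{proposition}\label{key}
There are constants $\delta,A>0$ such that {\rm(H1)--(H2)} imply
\begin{equation}\label{main}
\int_I\frac{b^2+\cN}{\lambda^4}\,dt\le\frac C{\bl}.
\end{equation}
When $\bl=1$, the hypotheses of Lemma \ref{flux} and Proposition \ref{lyap} hold on $I$, and $\cH=\beta+AG$ satisfies
\begin{equation}\label{H}
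\dot\cH+\mu(\beta^2+n^2+G)\le Cr^2,\qquad \sup_I(|\beta|+G)+\int(\beta^2+n^2+G)\,d\tau\lesssim\delta .
\end{equation}
\end{proposition}

\begin{proof}
Let $\bl=1$. Since $(\beta^2+n^2)d\tau=(b^2+\cN)\lambda^{-4}dt$, estimate \eqref{main} follows from \eqref{H} and scaling.

\textbf{Step 1: Initial values.} At time $t_0$ we have $w=\tilde Q_{\lambda_0,z_0}-Q-bP$. By (H2) and \eqref{dec}, the parameters of $\tilde Q_{\lambda_0,z_0}$ are close to $(1,0)$. Since $(w,f)=O(p)$ for $f\in\mathcal O$, the invertibility of the Jacobian used for \eqref{dec} gives
\[
|\lambda_0/\lambda-1|+|z_0-X|/\lambda+|b|\lesssim p .
\]
Hence $\|\nabla\eta\|_2\lesssim\delta\lambda+p$, $\cN\lesssim p^2$ and $\cF\lesssim p^2+b^2/\lambda$. Recall that $p^2\lesssim\lambda\delta^2$ and $|E_0|\le\delta$. Then \eqref{energy} gives $|\beta(t_0)|\lesssim\delta$, and so $G(t_0)\lesssim\delta^2$.

\textbf{Step 2: A lower bound for $\beta$.} By \eqref{energy} and \eqref{comp}, $\beta\ge-C(\delta+G)$ on $I$. So $|\beta|+G\le\cH+C\delta$ if $A$ is large.

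\textbf{Step 3: Bootstrap.} Suppose that
\[
|\beta|+G+\int_1^\tau(\beta^2+n^2)\,d\tau\le\delta_1
\]
on an initial subinterval of $I$. There $\int(\lambda_s/\lambda)^2ds\lesssim\delta_1$ by \eqref{mod}. Lemma \ref{flux}(i) with $\sigma=1$ and \eqref{trace2} give $\int r^2d\tau\lesssim\delta^2$.

Add $A$ times \eqref{G} to \eqref{ric}, with $A$ large enough to absorb $Cn^2$. Then take $\delta_1$ and $\delta$ small enough to absorb $AC(\beta^4+\nu\beta^2)$. This gives the first inequality in \eqref{H}. Integrating it, and using Steps 1 and 2, gives the second. For $\delta\ll\delta_1$ this improves the bootstrap assumption, which therefore holds on all of $I$.
\end{proof}

\section{Rigidity near the Soliton}\label{s:rig}

\subsection{Blow-Up in the Energy Space}\label{s:gen}

Assume \eqref{window} and $T<\infty$. Since $\|\nabla u\|_2\to\infty$, Proposition \ref{input}(iv) shows that, up to a sign, $u(t)\in\cU_{\delta^*}$ for $t$ near $T$. Also $\lambda\to0$. Choose $t_0$ with $\lambda(t_0)>\frac12\sup_{[t_0,T)}\lambda$; the admissible times contain an interval. By Remark \ref{start}, Proposition \ref{key} applies on $[t_0,T)$.

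We have $\lambda_t=\lambda^{-2}(m_0-b)$ and $(X_2)_t=\lambda^{-2}m_2$. By \eqref{mod} and \eqref{main}, both belong to $L^2(t_0,T)$. So $X_2$ converges and $\lambda=o((T-t)^{1/2})$. Hardy's inequality gives $\int\lambda^2(T-t)^{-2}dt<\infty$. It also follows that $\tau\to\infty$, and hence $X_1\to\infty$.

By \eqref{H} and \eqref{comp}, $|b|+\cN\lesssim\lambda$. So $\|\nabla\eta\|_2\to0$ by \eqref{energy}, and $\lambda\|\nabla u\|_2\to\|\nabla Q\|_2$. This proves Theorem \ref{A}(b), apart from the statements on $u^*$, which are treated in Section \ref{s:rad}.

\subsection{Weighted Estimates}

Let $\frac32\le K\le2$; in Theorem \ref{B} we may assume $K\le2$. Put
\[
k=K-\tfrac12\in[1,\tfrac32],\qquad M_K(g)=\|g\|_{\sigma_K}^2+\|\nabla g\|_{\sigma_{K-1}}^2 .
\]
Suppose that $\|u_0\|_{\sigma_K}<\infty$. Apply \eqref{kato} to $u$, with $\Theta=\Omega(x_1)$ built from $\sigma_K$. Then \eqref{slice} and Gronwall's lemma give
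\begin{equation}\label{smooth}
\int_0^{t'}M_K(u(t))\,dt\le C\Big(t',\|u_0\|_{\sigma_K},\sup_{[0,t']}\|u\|_{H^1}\Big),\qquad t'<T .
\end{equation}
In particular, $M_K(v(t_0))<\infty$ for almost every admissible $t_0$.

\begin{lemma}\label{weighted}
Assume {\rm(H1)--(H2)} with $\bl=1$ and $M_K(q_0)<\infty$. Let $\tau_2\in\tau(I)$ satisfy $\beta(\tau_2)\ge0$, or let $\tau_2=\infty$ if $\tau(I)=[1,\infty)$. For $\frac34\le j<1$, we have on $[1,\tau_2)$
\[
\tau^j|\beta|+\tau^k(G+p^2/\lambda)\le C,\qquad \int_1^{\tau_2}\big(\tau^j\beta^2+\tau^k(G+n^2+r^2)\big)d\tau\le C,
\]
where $C$ depends only on $j$, $K$ and a bound for $M_K(q_0)$.
\end{lemma}

\begin{proof}
Use Lemma \ref{flux}(i) with $(i,\sigma)=(0,\sigma_K)$ and $(1,\sigma_{K-1})$. By \eqref{trace} and \eqref{trace2},
\[
\int\tau^kr^2d\tau\le C,\qquad p^2\le C\lambda\tau^{-k},\qquad \nu\le C\tau^{-3/4}.
\]
Multiply the first inequality of \eqref{H} by $\chi=\min(\tau,N)^j$, with $N\ge1$. Since $0\le\dot\chi\le\chi/\tau$,
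\[
\dot\chi\,\cH\le\tfrac\mu2\chi(\beta^2+G)+C(\tau^{j-2}+G),
\]
and the last term is integrable. Hence
\[
\chi\cH(\tau)+\frac\mu2\int_1^\tau\chi(\beta^2+n^2)\,d\tau\le C .
\]
Now $\cH\ge\beta$. Either $\beta(\tau_2)\ge0$, or $\tau_2=\infty$ and $\beta\to0$ along a sequence, because $\beta\in L^2$. Letting $\tau\to\tau_2$ and then $N\to\infty$, we obtain
\[
\int_1^{\tau_2}\tau^j(\beta^2+n^2)\,d\tau\le C,\qquad \tau^j\beta\le C .
\]
Integrating \eqref{ric} from $\tau$ to $\tau_2$ gives $\beta\ge-C\int_\tau^{\tau_2}n^2\ge-C\tau^{-j}$. Consequently
\[
\tau^k(\beta^4+\nu\beta^2)\le C\tau^{3/4}\beta^2,
\]
which is integrable. To finish, multiply \eqref{G} by $\tau^k$, use $k\tau^{k-1}G\le\frac\mu2\tau^kG+CG$, and integrate.
\end{proof}

\subsection{The Two Regimes}\label{s:two}

Let $K>\frac32$, so that $k>1$, and choose $j$ with $j+k>2$. The function $Z=\exp\big((c-1)\int\beta\,d\tau\big)$ solves
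\[
\ddot Z=\mathcal VZ,\qquad \mathcal V=(c-1)\big(\dot\beta+(c-1)\beta^2\big).
\]
By \eqref{ode}, $|\mathcal V|\lesssim|\beta|n+n^2+|\beta|^3$. Lemma \ref{weighted} and the Cauchy--Schwarz inequality give $\gamma>0$ such that
\begin{equation}\label{tail}
\int_{\tau_1}^{\tau_2}\big(\tau|\mathcal V|+n+\beta^2\big)d\tau\le C\tau_1^{-\gamma},\qquad 1\le\tau_1<\tau_2 .
\end{equation}
Suppose that $\tau(I)=[1,\infty)$. By \eqref{ode} and \eqref{tail}, $\lambda Z^{1/(c-1)}$ has a positive limit. Since $\int^\infty\tau|\mathcal V|<\infty$, the equation for $Z$ has a basis of solutions with
\[
Z_1\to1,\quad \tau\dot Z_1\to0,\qquad\text{and}\qquad Z_2\sim\tau,\quad \dot Z_2\to1;
\]
see \cite[Chapter XI, \S9]{Ha}. As $Z>0$, one of the following holds:
\begin{equation}\label{alt}
\lambda\sim C\tau^{-1/(c-1)}\ \text{ and }\ (c-1)\tau\beta\to1,\qquad\text{or}\qquad \lambda\to\lambda_\infty>0 .
\end{equation}
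Since $dt=\lambda^2d\tau$, the interval $I$ is bounded in the first case and unbounded in the second.

If $T<\infty$, the first case holds on the interval of Section \ref{s:gen}. Then
\[
T-t=\int_\tau^\infty\lambda^2d\tau\sim\frac{c-1}{3-c}\tau\lambda^2,\qquad X_1\sim\tau,
\]
which gives \eqref{stable}.

In the setting of Theorem \ref{B}(b), we have $E_0>0$ by Theorem \ref{A}(a), whose proof in Section \ref{s:neg} does not use this section. By \eqref{scale}, $\lambda$ is bounded. So Remark \ref{start} applies on some $[t_0,\infty)$ with $M_K(q_0)<\infty$, and the second case of \eqref{alt} holds. By Lemma \ref{weighted}, $b$ and $\cN$ tend to zero. By \eqref{tail}, $m\in L^1(d\tau)$. This proves Theorem \ref{B}(b).

\section{Openness of the Blow-Up Branch}

Let $u$ blow up at $T<\infty$, and let $u^i_0\to u_0$ in $H^1$ within the class of Theorem \ref{B}(c). Choose $t_0$ such that
\[
\|\nabla u(t_0)\|_2=\min_{[t_0,T)}\|\nabla u\|_2,\qquad 4|E_0|<\alpha^*\|\nabla u(t_0)\|_2^2 .
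\]
Fix a short interval $[t_0,t_0+h]$ on which $\|\nabla u\|_2\le1.1\|\nabla u(t_0)\|_2$. By \eqref{smooth} and continuous dependence, it contains times $t_0^i$ at which $M_K(u^i(t_0^i))$ is bounded independently of $i$.

Let $I_i$ be the largest interval starting at $t_0^i$ on which $u^i$ exists and $\|\nabla u^i\|_2>\frac12\|\nabla u(t_0)\|_2$. For large $i$, Proposition \ref{input}(iv) and Remark \ref{start} give (H1)--(H2) on $I_i$, with $\bl=3\lambda(t_0)$. The constant in \eqref{tail} is thus independent of $i$.

By \eqref{alt} and continuous dependence, we can choose $t'$ close to $T$ with the following property for all large $i$. The parameters of $u^i$ at $t'$ are such that $\tau_1=\tau(t')$ is as large as we wish, $\lambda(\tau_1)$ is as small as we wish, and $(c-1)\tau_1\beta(\tau_1)\ge\frac12$. Normalize $Z(\tau_1)=1$, so that $z=\dot Z(\tau_1)\ge1/(2\tau_1)$.

As long as $z/2\le\dot Z\le2z$, we have $\beta>0$ and $Z\le4z\tau$. So \eqref{tail} applies and gives
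\[
|\dot Z-z|\le4Cz\tau_1^{-\gamma}\le z/4,\qquad \lambda\le2\lambda(\tau_1)Z^{-1/(c-1)} .
\]
By continuity, these bounds hold on the rest of $I_i$. The second one shows that $I_i$ extends to the maximal time $T_i$ of $u^i$. Since $Z$ grows linearly and $2/(c-1)>1$, we get $T_i-t'=\int\lambda^2d\tau<\infty$. This proves Theorem \ref{B}(c).

\section{Asymptotic Radiation in the Blow-Up Regime}\label{s:rad}

We return to the setting of Section \ref{s:gen}. The radiation solves
\[
\partial_tv+\partial_1\Delta v=\lambda^{-4}\mathcal S(y)-3v^2\partial_1v,\qquad
\mathcal S=\ls\Lambda Q+m\cdot\nabla Q-3\partial_1(Q^2\eta+Q\eta^2).
\]
Let $U(t)=e^{-t\partial_1\Delta}$ and $v^\sharp(t)=U(-t)v(t)$. To estimate the contribution of $\mathcal S$, test it against a free wave $g=U(t)g_0$. By \eqref{sob} and \eqref{mod},
\[
\Big|\int\lambda^{-4}\mathcal S\,g\,dx\Big|=\lambda^{-3}|(\mathcal S,\tilde g)|\lesssim\lambda^{-3}(|b|+\cN^{1/2})\big(\|\tilde g\|_\omega+\|\nabla\tilde g\|_\omega\big).
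\]
By Lemma \ref{flux}(ii), $\int(\|\tilde g\|_\omega^2+\|\nabla\tilde g\|_\omega^2)\,ds\lesssim\|g_0\|_2^2$.

For the cubic term, recall that $\|U(t)\|_{L^1\to L^\infty}\lesssim|t|^{-2/3}$ \cite[Lemma 2.3]{LP2}. By \cite{KT}, $U(t)$ maps $L^2$ into $L^3_tL^\infty_x\cap L^6_tL^4_x$. Duality gives, for $t<t'<T$,
\begin{equation}\label{cauchy}
\|v^\sharp(t')-v^\sharp(t)\|_2\lesssim\Big(\int_{\tau(t)}^\infty\lambda(\beta^2+n^2)\,d\tau\Big)^{\frac12}+\|v^2\partial_1v\|_{Y(t,T)},
\end{equation}
where $Y$ is either $L^{3/2}_tL^1_x$ or $L^{6/5}_tL^{4/3}_x$.

\subsection{Convergence in $L^2$}

By the Gagliardo--Nirenberg inequality and \eqref{energy},
\begin{equation}\label{cubic}
\|v^2\partial_1v\|_1\lesssim\|\nabla v\|_2^2\lesssim|E_0|+\lambda^{-2}(|b|+\cN).
\end{equation}
The right-hand side is in $L^2(t_0,T)$, by \eqref{main}. So \eqref{cauchy} shows that $v^\sharp$, and hence $v$, converges in $L^2$. The mass of the limit $u^*$ is given by $\|u_0\|_2^2=\|Q\|_2^2+2C_Qb+\|v\|_2^2$, since $b\to0$. Theorem \ref{A}(b) is proved.

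\subsection{Convergence in $H^s$}

Assume also a moment of order $K>\frac32$. By \eqref{alt}, $\lambda/\tau\asymp\lambda^c$. Lemma \ref{weighted} and \eqref{comp} give $|b|+\cN\lesssim\lambda^c$. Therefore $\|v^\sharp\|_{H^1}\lesssim\lambda^{c/2-1}$, and the first term in \eqref{cauchy} is $O(\lambda^{c/2})$.

Suppose that the left-hand side of \eqref{cauchy} is $O(\lambda(t)^a)$. Interpolate with the $H^1$ bound on each time interval where $\lambda\asymp2^{-i}$, and sum over $i$. This shows that $v^\sharp$ converges in $H^s$ whenever
\[
0\le s<\frac a{a+1-c/2}.
\]
We apply this twice, using $T-t\asymp\lambda^{3-c}$.

First, \eqref{cubic} gives $\|v^2\partial_1v\|_{L^{3/2}L^1}\lesssim(T-t)^{2/3}\lambda^{c-2}\asymp\lambda^{c/3}$. With $a=c/3$, we obtain convergence for $s<2c/(6-c)$. This exceeds $\frac34$ because $c>\frac{18}{11}$. So $v$ is bounded in $H^{3/4}\subset L^8$.

Next, $\|v^2\partial_1v\|_{4/3}\le\|v\|_8^2\|\nabla v\|_2\lesssim\lambda^{c/2-1}$. Hence
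\[
\|v^2\partial_1v\|_{L^{6/5}L^{4/3}}\lesssim(T-t)^{5/6}\lambda^{c/2-1}\asymp\lambda^{3/2-c/3}\le\lambda^{c/2},
\]
because $c<\frac95$. With $a=c/2$, we obtain convergence for all $s<c/2$. Theorem \ref{B}(a) is proved.

\section{Blow-Up for $E_0\le0$}\label{s:neg}

Assume \eqref{window} and $E_0\le0$. By time reversal, it is enough to show that $T<\infty$. By Proposition \ref{input}(iv), up to a sign, $u(t)\in\cU_{\delta^*}$ on $[0,T)$. By \eqref{energy},
\[
|E_0|+\|\nabla v\|_2^2\lesssim\lambda^{-2}(|b|+\cN).
\]
If $\lambda$ is bounded, choose $t_0$ with $\lambda(t_0)>\frac12\sup\lambda$. Remark \ref{start} and \eqref{main} then give
\begin{equation}\label{finite}
\int_{t_0}^T\big(E_0^2+\|\nabla v\|_2^4\big)\,dt<\infty .
\end{equation}

\textbf{Case 1: $E_0<0$.} By \eqref{scale}, $\lambda$ is bounded. So \eqref{finite} holds, and $T<\infty$.

\medskip
\textbf{Case 2: $E_0=0$.} Suppose that $T=\infty$. We claim that there are $t_i\to\infty$ and $\bl_i\to\infty$ such that
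\begin{equation}\label{seq}
2\sup_{[0,t_i]}\lambda\le\bl_i,\qquad \|v(t_i)\|_2+\bl_i\|\nabla v(t_i)\|_2\le\delta .
\end{equation}
If $\lambda$ is unbounded, take $t_i$ with $\lambda(t_i)=\max_{[0,t_i]}\lambda\to\infty$, and $\bl_i=2\lambda(t_i)$. Then \eqref{seq} follows from $\|\eta\|_{H^1}\lesssim\delta^*$. If $\lambda$ is bounded, \eqref{finite} provides $t_i\to\infty$ with $\|\nabla v(t_i)\|_2\to0$, and we let $\bl_i\to\infty$ slowly enough.

Let $\check\lambda(t),\check b(t),\check\cN(t)$ be the quantities given by the decomposition \eqref{dec} of the reflected function $u(t,-x_1,x_2)$. By \eqref{scale}, $\check\lambda\le2\lambda$. The function $u(t_i-t,-x_1,x_2)$ solves \eqref{ZK}. By \eqref{seq}, it satisfies (H1)--(H2) on $[0,t_i)$ with $\bl=\bl_i$, where $q_0$ is the reflection of $v(t_i)$. By \eqref{main},
\[
\int_0^{t_i}\frac{\check b^2+\check\cN}{\check\lambda^4}\,dt\le\frac C{\bl_i}\longrightarrow0 .
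\]
The integrand does not depend on $i$, so it vanishes. Thus $u$ is a soliton, which contradicts \eqref{window}. Theorem \ref{A}(a) is proved.

\section{Optimality of the Moment Condition}\label{s:opt}

\paragraph{Step 1: The data.} Let $\chi\ge0$ be smooth, equal to $0$ on $(-\infty,3]$ and to $1$ on $[4,\infty)$. Set
\[
f(x)=\frac{\chi(x_1)}{x_1\log x_1}\exp\Big(-\frac{x_1x_2^2}{(\log x_1)^{3/2}}\Big).
\]
This function is Lipschitz and even in $x_2$, and $\int f(x_1,0)dx_1=\infty$. Its transverse width is $x_1^{-1/2}(\log x_1)^{3/4}$. For $x_1\ge3$, with norms in $L^2_{x_2}$,
\begin{equation}\label{f}
\|f\|^2\lesssim\frac{x_1^{-5/2}}{(\log x_1)^{5/4}},\qquad \|\nabla f\|^2\lesssim\frac{x_1^{-3/2}}{(\log x_1)^{11/4}},\qquad \|\partial_1\Delta f\|^2\lesssim\frac{x_1^{-5/2}}{(\log x_1)^{17/4}} .
\end{equation}
Hence $M_{3/2}(f)<\infty$. Also $\|\partial_1\Delta f\|_{\sigma_*}<\infty$, where $\sigma_*(\xi)=(2+\xi_+)^{3/2}\log^3(2+\xi_+)$.

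For small $a>0$, take $u_0=Q+q_0$ with $q_0=aQ+a^2f$. Then \eqref{window} holds and $E_0=-a\|Q\|_2^2+O(a^2)<0$, so $T<\infty$. Let $\bl=(\delta/|E_0|)^{1/2}$. For $a$ small, Proposition \ref{input}(iv) and \eqref{scale} give $\lambda\le\bl$, while $\bl\|\nabla q_0\|_2\lesssim a^{1/2}$. So (H1)--(H2) hold on $[0,T)$. By symmetry and uniqueness of the decomposition, $X_2=0$.

We normalize as usual, and again write $f$ for the transform of $a^2f$. The properties above persist for large $x_1$, with constants that now depend on $a$. Lemma \ref{weighted} with $K=\frac32$ gives
\begin{equation}\label{endpoint}
\int_1^\infty\tau(n^2+r^2)\,d\tau<\infty .
\end{equation}

\paragraph{Step 2: A consequence of the stable law.} Suppose that $(T-t)^{1/(3-c)}\|\nabla u\|_2$ has a limit in $(0,\infty)$. Then $\lambda\sim C\tau^{-1/(c-1)}$. By \eqref{ode} and \eqref{endpoint}, for each $N>1$,
\[
\int_\tau^{N\tau}\beta\,d\tau\longrightarrow\frac{\log N}{c-1}.
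\]
By \eqref{ric} and \eqref{endpoint}, $\beta(\tau')\le\beta(\tau)+o(1/\tau)$ uniformly for $\tau'\ge\tau$. Letting $N\downarrow1$, we deduce that $(c-1)\tau\beta\to1$. Thus $b>0$ for large $\tau$, and $\Gamma=\log(b/\lambda^c)$ converges.

\paragraph{Step 3: The law for $\Gamma$.} Let
\[
\zeta=C_Q^{-1}\big(\partial_1P-\tfrac c2\Lambda Q\big)\in\mathcal Y,\qquad \Xi=\int_{-\infty}^{y_1}\zeta,\qquad h=(1-\Delta)\zeta,\qquad J=(w,\Xi).
\]
By Proposition \ref{input}(i) and \eqref{defc}, we have $(F,g_Q)_{L^2(\R)}=-2cC_Q$ and $\int F=-\int g_Q=\int Q$. It follows that
\[
C_QL\zeta=\Lambda Q+6PQ\partial_1Q+cQ,\qquad (\Lambda Q,\Xi)=c-\frac{(\Lambda P,Q)}{C_Q},\qquad (\nabla Q,\Xi)=0,
\]
and
\begin{equation}\label{nonzero}
\int h=\int\zeta=\frac{c-2}{2C_Q}\int Q\ne0 .
\end{equation}
The functions $\Xi,\nabla\Xi,\Lambda\Xi$ are $O(\Pi(-y_1,y_2))$. Their pairings with $w$ are therefore $O(\lambda^{-1/2}\cF^{1/2})=O(G^{1/2})$. In particular, $J$ is bounded. Equation \eqref{weq} can be written as
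\[
w_s=\partial_1Lw+\ls\Lambda w+m\cdot\nabla w-\partial_1(3Q^2\tq+R-\tq^3)+m_0\Lambda Q+m\cdot\nabla Q+\cR .
\]
Pair it with $\Xi$, and use $-(w,L\zeta)+(3Q^2\tq,\zeta)=-(\varepsilon,L\zeta)+(\tq,h)$. This gives
\[
J_s=-(\varepsilon,L\zeta)+m_0(\Lambda Q,\Xi)+(\tq,h)+O\big((|b|+\cN^{1/2})G^{1/2}+b^2+\cN+p^2\big).
\]
On the other hand, \eqref{beq} and $(\varepsilon,Q)=0$ give
\[
\Gamma_s=\frac{b_s+cb^2}b-cm_0=(\varepsilon,L\zeta)-m_0(\Lambda Q,\Xi)+O(\cN/b+b^2).
\]
Adding the two identities,
\[
\dot\Gamma+\dot J=\lambda^{-1}(\tq,h)+O\big(n^2/\beta+\beta^2+n^2+G+r^2\big).
\]
The error is integrable, by \eqref{H}, \eqref{endpoint} and Step 2. Hence
\begin{equation}\label{bounded}
\int_1^\tau\lambda^{-1}(\tq,h)\,d\tau\quad\text{is bounded as }\tau\to\infty .
\end{equation}

\paragraph{Step 4: Replacing $q$ by $f$.} The difference $d=q-f$ solves
\[
\partial_td+\partial_1\Delta d=-\partial_1\Delta f-3q^2\partial_1q,
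\]
and its initial value decays exponentially. By \eqref{mono} with $\Theta=\Omega(x_1)$ and Gronwall's lemma, $M_{3/2}(q(t))$ is bounded on $[0,T]$. So $\int(2+(x_1)_+)\sqrt{\rho_0\rho_1}\,dx_1\lesssim1$. Since $|\partial_1\rho_0|\lesssim\sqrt{\rho_0\rho_1}$, we also get $\rho_0\lesssim(2+(x_1)_+)^{-1}$. Then \eqref{slice} gives $\int\sigma_*q^4\lesssim1$.

By Theorem \ref{lwp}, $\partial_1q\in L^1(0,T;L^\infty)$. Thus the source term for $d$ belongs to $L^1(0,T;L^2(\sigma_*))$, and Lemma \ref{flux}(ii) gives $\Fl_{\sigma_*}[d]<\infty$. Moreover $\Fl_{\sigma_{1/2}}[\partial_2q]<\infty$ by Lemma \ref{flux}(i), and \eqref{f} gives
\[
\Fl_{\sigma_{1/2}}[\partial_2f]\lesssim\int_1^\infty\frac{d\tau}{\tau\log^{11/4}(2+\tau)}<\infty .
\]
By \eqref{trace2},
\[
\int_1^\infty\tau\log^{3/2}(2+\tau)\,\lambda^{-2}\|\tilde d\|_\omega^2\,d\tau<\infty .
\]
Therefore $\lambda^{-1}(\tilde d,h)\in L^1(d\tau)$, by the Cauchy--Schwarz inequality. Finally,
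\[
\lambda^{-1}(\tilde f,h)=\int f(X+\lambda y)h(y)\,dy=f(X_1,0)\int h+O(\lambda),
\]
and $\lambda\in L^1(d\tau)$ because $c<2$. So \eqref{bounded} and \eqref{nonzero} imply that $\int f(X_1,0)\,d\tau<\infty$. This is impossible, since $\dot X_1\asymp1$ and $\int f(x_1,0)dx_1=\infty$. Theorem \ref{B}(d) is proved.

\begin{thebibliography}{MMR15}
\bibitem[Boz26]{Bo} F. Bozgan, \emph{Infinite-point blow-up rates for the critical two-dimensional Zakharov--Kuznetsov equation}, arXiv:2612.06354.
\bibitem[BGMY24]{BGMY} F. Bozgan, T.-E. Ghoul, N. Masmoudi, K. Yang, \emph{Blow-up dynamics for the $L^2$-critical case of the two-dimensional Zakharov--Kuznetsov equation}, arXiv:2406.06568. Numbering refers to the version containing the interval-arithmetic appendix.
\bibitem[CLY24a]{CLY1} G. Chen, Y. Lan, X. Yuan, \emph{On the near soliton dynamics for the 2D cubic Zakharov--Kuznetsov equations}, arXiv:2407.00300.
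\bibitem[CLY24b]{CLY2} G. Chen, Y. Lan, X. Yuan, \emph{Nonexistence of minimal mass blow-up solution for the 2D cubic Zakharov--Kuznetsov equation}, arXiv:2412.02131.
\bibitem[CMPS16]{CMPS} R. C\^ote, C. Mu\~noz, D. Pilod, G. Simpson, \emph{Asymptotic stability of high-dimensional Zakharov--Kuznetsov solitons}, Arch. Ration. Mech. Anal. 220 (2016).
\bibitem[FHRY18]{FHRY} L. G. Farah, J. Holmer, S. Roudenko, K. Yang, \emph{Blow-up in finite or infinite time of the 2D cubic Zakharov--Kuznetsov equation}, arXiv:1810.05121.
\bibitem[Har64]{Ha} P. Hartman, \emph{Ordinary Differential Equations}, Wiley, 1964.
\bibitem[Kat83]{Kato} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983).
\bibitem[KT98]{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem[KRS21]{KRS} C. Klein, S. Roudenko, N. Stoilov, \emph{Numerical study of Zakharov--Kuznetsov equations in two dimensions}, J. Nonlinear Sci. 31 (2021).
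\bibitem[LP09]{LP1} F. Linares, A. Pastor, \emph{Well-posedness for the two-dimensional modified Zakharov--Kuznetsov equation}, SIAM J. Math. Anal. 41 (2009).
\bibitem[LP11]{LP2} F. Linares, A. Pastor, \emph{Local and global well-posedness for the 2D generalized Zakharov--Kuznetsov equation}, J. Funct. Anal. 260 (2011).
\bibitem[MM02]{MM} Y. Martel, F. Merle, \emph{Blow up in finite time and dynamics of blow up solutions for the $L^2$-critical generalized KdV equation}, J. Amer. Math. Soc. 15 (2002).
\bibitem[MMR14]{MMR1} Y. Martel, F. Merle, P. Rapha\"el, \emph{Blow up for the critical generalized Korteweg--de Vries equation. I: Dynamics near the soliton}, Acta Math. 212 (2014).
\bibitem[MMR15]{MMR3} Y. Martel, F. Merle, P. Rapha\"el, \emph{Blow up for the critical gKdV equation III: exotic regimes}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 14 (2015).
\bibitem[MP26]{MP} Y. Martel, D. Pilod, \emph{Continuum of finite point blowup rates for the critical generalized Korteweg--de Vries equation}, arXiv:2601.20801.
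\bibitem[Wei83]{W} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).
\end{thebibliography}

\end{document}
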